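\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,geometry,natbib,enumitem,algorithm,algorithmic}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{example}{Example}
\newenvironment{proofof}[1]{\par\medskip\noindent\textbf{Proof of #1.} }{\ \rule{0.5em}{0.5em}\par\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\F}{\mathrm{F}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator*{\argmax}{argmax}
\numberwithin{equation}{section}

\title{\textsc{Optimal Polynomial-Time Estimation of Tree Metrics from Noisy Distances}}
\author{Claude}
\date{Autonomous unpublished manuscript}

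\begin{document}
\maketitle

\begin{abstract}
Fitting a tree to noisy pairwise distances is a basic task in phylogenetics and hierarchical clustering, and its least squares formulation is NP-hard. We determine how much accuracy is lost by insisting on polynomial time. Each distance between the $n$ leaves of an unknown weighted tree is observed once, with independent sub-Gaussian noise of level $\sigma$. The minimax total squared error is of order $\sigma^2 n\log n$, and least squares attains it. We give a polynomial-time estimator whose error is $O(\sigma^2 n^{3/2})$ for every tree, with no logarithmic factor and no condition on shape, edge lengths or diameter. Conversely, a polynomial-time estimator with error $o(\sigma^2n^{3/2})$ would find planted cliques of size $o(\sqrt n)$. Under the planted clique conjecture, the optimal polynomial-time rate is therefore exactly $\sigma^2n^{3/2}$.
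\end{abstract}

\section{Introduction}

Trees are the standard description of evolutionary and hierarchical relationships, and they are often inferred from a table of estimated distances. \citet{cavalli1967} proposed choosing the tree that minimizes the sum of squared residuals. This minimization is NP-hard \citep{day1987}, so practice relies on heuristics and approximation algorithms. Worst-case hardness, however, leaves the statistical question open. If the data really are a tree metric plus noise, how accurately can the metric be recovered in polynomial time, and is least squares any better?

The available guarantees do not answer this question. With $n$ leaves and noise level $\sigma$, the raw data have total squared error of order $\sigma^2n^2$. The optimal residual sum of squares has the same order, so even a constant-factor approximation to it certifies no improvement over the raw data. Consistency results for neighbor joining need long edges, and risk bounds for spectral methods deteriorate with the diameter of the tree. We know of no earlier polynomial-time estimator whose error is shown to be $o(\sigma^2n^2)$ uniformly over tree metrics.

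We construct a polynomial-time estimator with error $O(\sigma^2n^{3/2})$ (Theorem~\ref{thm:upper}). It splits the distance matrix into additive row and column effects and a hierarchical interaction, and estimates both by semidefinite programming. The result has three features.

First, it holds for every tree. The tree may be arbitrarily unbalanced, and its edges may be far longer or far shorter than $\sigma$. Second, the noise need not be Gaussian or identically distributed. Third, the rate cannot be improved if the planted clique conjecture is true (Theorem~\ref{thm:clique} and Corollary~\ref{cor:sharp}). Least squares has error $O(\sigma^2n\log n)$, which is minimax (Theorem~\ref{thm:minimax}). The price of polynomial time is thus a factor of order $\sqrt n/\log n$.

The main difficulty is that the signal is unbounded. A tree may branch at $n$ widely separated heights, and the usual analysis of a clustering relaxation costs $n^{3/2}$ at each of them. We show that a leaf needs to be charged only at heights where the size of its cluster drops by half, so that its charges form a geometric series. A second difficulty is that this argument needs a root, whereas rooting at an observed leaf adds an error of order $\sigma$ to every entry. We find a sufficiently accurate root through a version of the Helly property of trees that is stable under perturbations of small operator norm.

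\paragraph{Related literature}
Approximation algorithms for tree fitting were given by \citet{agarwala1999} for the maximum norm, by \citet{ailon2011} for all $\ell_p$ norms, and by \citet{cohenaddad2021}, who obtain a constant factor for the $\ell_1$ norm. From this line of work we take the reduction from trees to ultrametrics by rooting, and the treatment of an ultrametric as one correlation clustering problem per level. Our rooting step uses the description of the points of a tree as minimal solutions of $\rho_i+\rho_j\ge D_{ij}$ \citep{dress1984}.

Statistical work on noisy distances has concentrated on recovering the topology under separation conditions. \citet{atteson1999} treats bounded errors, and \citet{gascuel2016} treat independent Gaussian errors. \citet{balakrishnan2011} study spectral clustering of balanced hierarchies, and \citet{arunachaleswaran2022} reconstruct ultrametric trees from noisy experiments on triples. We impose no separation and measure the error in the distances. For bounded matrices, singular value thresholding gives guarantees in this loss \citep{chatterjee2015}.

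The relaxation that we use at each level is the standard one for correlation clustering \citep{swamy2004,charikar2005}. For a single noisy partition, such relaxations were analyzed by \citet{mathieu2010} and \citet{guedon2016}. Our contribution is to control all levels together at the cost of one. The halving count behind this is familiar from heavy-path decompositions \citep{sleator1983}.

Planted clique reductions in statistics go back to \citet{berthet2013} and \citet{ma2015}. We convert bits into Gaussian variables with a rejection kernel, as in \citet{brennan2018}. Our hard instances have about $\sqrt n$ clusters. The exponent $3/2$ for such instances agrees with the low-degree lower bounds for block models of \citet{luo2024}.

\medskip
Section~\ref{sec:method} describes the model and the estimator. Section~\ref{sec:upper} bounds its risk, Section~\ref{sec:lower} gives the statistical and computational limits, and Section~\ref{sec:conclusion} lists what remains open. The proofs are in the appendices.

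\section{Method}\label{sec:method}

We write $[n]=\{1,\dots,n\}$ and assume $n\ge4$. The Frobenius and operator norms are $\|\cdot\|_\F$ and $\|\cdot\|_\op$, and $\langle A,B\rangle=\sum_{i,j}A_{ij}B_{ij}$. Logarithms are natural. The letters $c$ and $C$ denote positive absolute constants whose values may change.

\subsection{Tree Metrics}

Let $T$ be a finite tree with leaf set $[n]$ and nonnegative edge lengths, and let $d$ be the path distance on $T$. The matrix $D=(d(i,j))_{i,j\in[n]}$ is a \emph{tree metric}. We denote the set of these matrices by $\mc D_n$. Edges of length zero are allowed, so we may assume that all internal vertices have degree three. A \emph{point} of $T$ may lie inside an edge.

\begin{example}[Clusters]\label{ex:clusters}
Partition $[n]$ into blocks and let $0\le\alpha\le\gamma$. For $i\ne j$, put $D_{ij}=\alpha$ if $i$ and $j$ share a block and $D_{ij}=\gamma$ otherwise. This is the metric of a star of stars. When the blocks are pairs, $D$ has at least $n/2$ eigenvalues of absolute value at least $\gamma$. Tree metrics therefore need not be close to matrices of low rank.
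\end{example}

\begin{example}[Hierarchical random graphs]\label{ex:hrg}
In the model of \citet{clauset2008}, each internal vertex of a rooted tree carries a probability. Two leaves are linked, independently of other pairs, with the probability $P_{ij}$ carried by their last common ancestor. If the probabilities increase away from the root, then $D_{ij}=1-P_{ij}$ for $i\neq j$ defines a tree metric. One minus the link indicator is an unbiased observation of $D_{ij}$.
\end{example}

\subsection{Data}

We observe $Y=D+Z$, where $D\in\mc D_n$ is unknown and $Z$ is a symmetric noise matrix with zero diagonal. An upper bound $\sigma$ on the noise level is known. The risk of an estimator $\hat D$ is $\E\|\hat D-D\|_\F^2$.

\subsection{Estimation}

Choose any point $o$ of $T$ as a root and put $r_i=d(o,i)$. Then
\begin{equation}\label{eq:decomp}
D_{ij}=r_i+r_j-2G_{ij},
\end{equation}
where $G_{ij}\ge0$ is the depth of the last common ancestor of $i$ and $j$. For $t\in\R$ define
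\[
X^t_{ij}=\ind\{G_{ij}\ge t\}\quad(i\ne j),\qquad X^t_{ii}=1 .
\]
This is the matrix of an equivalence relation, whose classes we call the \emph{clusters of level $t$}. The clusters split as $t$ increases. We first estimate $r$ for some root, and then estimate each $X^t$. The tuning parameters are
\begin{equation}\label{eq:tuning}
\eta=8\sigma\sqrt n,\qquad \beta=1000\,\sigma,\qquad h=\sigma n^{-1/4},\qquad w=\eta/2+2\beta .
\end{equation}
We have not tried to optimize the constants.

\subsubsection{Estimate the row and column effects}

The distances from any point of $T$ satisfy $r_i+r_j\ge D_{ij}$. We look for a smallest vector with this property, allowing the data to be corrected by a matrix of small operator norm:
\begin{equation}\label{eq:root}
\min_{\rho\in\R^n,\;H=H^\top}\ \sum_{i}\rho_i
\quad\text{subject to}\quad \|H\|_\op\le\eta,\quad \rho_i+\rho_j\ge Y_{ij}-H_{ij}\ \text{ for all } i,j\in[n].
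\end{equation}
The constraints with $i=j$ bound $\rho$ from below, so a minimizer exists. A few of its coordinates may be inaccurate. To repair them, let $q_i$ be the $\lceil n/6\rceil$-th largest of the numbers $Y_{ij}-\rho_j$, $j\in[n]$, and let $\hat r_i$ be the point of $[q_i-\beta,q_i+\beta]$ nearest to $\rho_i$.

\subsubsection{Estimate the clusters at each level}

For $i\neq j$, the quantity $W_{ij}=(\hat r_i+\hat r_j-Y_{ij})/2$ is a noisy version of $G_{ij}$. Let $\mc X$ be the set of positive semidefinite $n\times n$ matrices with unit diagonal and nonnegative entries. It contains every $X^t$, and its members have entries in $[0,1]$. We estimate $X^t$ by
\begin{equation}\label{eq:level}
\hat X^t\in\argmax_{X\in\mc X}\ \sum_{i\ne j}(W_{ij}-t)X_{ij}.
\end{equation}

\subsubsection{Add up the levels}

Only levels near $W_{ij}$ matter for the pair $(i,j)$. Put
\[
\mc T_{ij}=h\Z\cap(W_{ij}-w,\,W_{ij}+w],\qquad \mc T=\bigcup_{i\ne j}\mc T_{ij}.
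\]
The estimator has zero diagonal and, for $i\ne j$,
\begin{equation}\label{eq:final}
\hat G_{ij}=h\Big\lfloor\frac{W_{ij}-w}{h}\Big\rfloor+h\sum_{t\in\mc T_{ij}}\hat X^t_{ij},
\qquad \hat D_{ij}=\hat r_i+\hat r_j-2\hat G_{ij}.
\end{equation}

\begin{algorithm}[h]
\caption{Estimation of a tree metric}\label{alg}
\begin{algorithmic}
\REQUIRE The matrix $Y$ and the noise level $\sigma$.
\ENSURE The estimate $\hat D$.
\STATE \textbf{Step 1.} Solve \eqref{eq:root}, and clip each $\rho_i$ to $[q_i-\beta,q_i+\beta]$ to obtain $\hat r$.
\STATE \textbf{Step 2.} Form $W$, and solve \eqref{eq:level} for every $t\in\mc T$.
\STATE \textbf{Step 3.} Return the matrix $\hat D$ in \eqref{eq:final}.
\end{algorithmic}
\end{algorithm}

Since $|\mc T|\le n^2(2w/h+1)=O(n^{11/4})$, the number of semidefinite programs is polynomial in $n$ whatever the diameter of the tree.

\section{Theory for Estimation}\label{sec:upper}

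We make one assumption on the noise and none on the tree.

\begin{assumption}[Noise]\label{ass:noise}
The variables $Z_{ij}$, $i<j$, are independent, and $\E e^{\lambda Z_{ij}}\le e^{\lambda^2\sigma^2/2}$ for all $\lambda\in\R$.
\end{assumption}

In particular, the noise is centered. The assumption covers Gaussian errors with unequal variances, and Example~\ref{ex:hrg} with $\sigma=1/2$. It implies that the event $\mc A=\{\|Z\|_\op\le\eta\}$ has probability at least $1-e^{-n}$ (see Appendix~\ref{app:upper}).

\subsection{Analysis of the root}

\begin{lemma}\label{lem:root}
On $\mc A$ there is a point $o$ of $T$ such that $r=(d(o,i))_{i\in[n]}$ satisfies
\[
\|\hat r-r\|_1\le20\eta,\qquad \|\hat r-r\|_\infty\le2\beta,\qquad\text{and hence}\qquad \|\hat r-r\|_2^2\le C\sigma^2\sqrt n .
\]
\end{lemma}

A single row of $Y$ can have squared error of order $\sigma^2n$, so the lemma gains a factor $\sqrt n$ over rooting at a leaf. The point $o$ depends on the noise. The next step must therefore hold for all roots at once.

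\subsection{Analysis of the levels}

Given a root and a matrix $\hat X^t\in\mc X$, we weight each error by its distance from the level:
\[
\mc E_t=\sum_{i\ne j}|G_{ij}-t|\,|\hat X^t_{ij}-X^t_{ij}| .
\]

\begin{lemma}\label{lem:noise}
Fix $T$ and $h\in(0,1]$. Let $\zeta$ be a symmetric matrix with zero diagonal that satisfies Assumption~\ref{ass:noise} with $\sigma=1$. There is a random variable $\Xi\ge0$, depending only on $T$ and $\zeta$, with $\E\,\Xi\le Cn^{3/2}$ and the following property. For every root, every finite set $\mc T\subset h\Z$ and every choice of matrices $\hat X^t\in\mc X$,
\[
h\sum_{t\in\mc T}\langle\zeta,\hat X^t-X^t\rangle\le\frac h2\sum_{t\in\mc T}\mc E_t+\Xi .
\]
\end{lemma}

The remainder $\Xi$ does not grow with the number of levels. Together, the two lemmas give the main result.

\begin{theorem}[Risk in polynomial time]\label{thm:upper}
Under Assumption~\ref{ass:noise}, the output of Algorithm~\ref{alg} satisfies
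\[
\E\|\hat D-D\|_\F^2\le C\sigma^2n^{3/2}\qquad\text{for every }D\in\mc D_n .
\]
\end{theorem}

The root mean squared error of a distance is thus $O(\sigma n^{-1/4})$, although each distance is observed only once.

\paragraph{Remark} The programs need not be solved exactly. The proof applies, with other values of the constants in the bounds, to feasible points whose objective values are within $\sigma/n$ of optimal. In \eqref{eq:level} these errors add up to $h|\mc T|\sigma/n=O(\sigma^2n^{3/2})$. For rational data, such points can be found in time polynomial in the input length.

\paragraph{Remark} The matrix $\hat D$ need not be a tree metric. \citet{ailon2011} give a polynomial-time algorithm that fits a tree metric to a dissimilarity matrix, with Frobenius error within a factor $a_n=O(\sqrt{\log n\log\log n})$ of optimal. Applied to the entrywise positive part of $\hat D$, it returns $\tilde D\in\mc D_n$ with $\|\tilde D-D\|_\F\le(1+a_n)\|\hat D-D\|_\F$. So a tree with risk $O(\sigma^2n^{3/2}\log n\log\log n)$ can also be computed in polynomial time.

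\section{Theory for Optimality}\label{sec:lower}

\subsection{The minimax rate}

Without a limit on running time, standard arguments give the following benchmark.

\begin{theorem}\label{thm:minimax}
Let $\hat D^{\mathrm{LS}}$ minimize $\|Y-D'\|_\F$ over $D'\in\mc D_n$.
\begin{enumerate}[label=(\roman*)]
\item Under Assumption~\ref{ass:noise}, $\E\|\hat D^{\mathrm{LS}}-D\|_\F^2\le C\sigma^2n\log n$ for every $D\in\mc D_n$.
\item If the errors are independent $\mc N(0,\sigma^2)$ variables and $n$ is large enough, then every estimator has risk at least $c\sigma^2n\log n$ at some $D\in\mc D_n$.
\end{enumerate}
\end{theorem}

\subsection{The computational limit}

Let $\mc G(m,k)$ be the random graph on $m$ vertices in which a uniformly chosen set of $k$ vertices is a clique and all other pairs are linked independently with probability $1/2$. For each fixed $c>0$, a planted clique of size $c\sqrt m$ can be found in polynomial time \citep{alon1998}. The planted clique conjecture, which goes back to \citet{jerrum1992}, asserts that this order is best possible. We use its search form.

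\begin{assumption}[Planted clique conjecture]\label{ass:pc}
Let $\log^2m\le k_m=o(\sqrt m)$. For every randomized polynomial-time algorithm that is given $k_m$ and a sample of $\mc G(m,k_m)$, the probability of returning a clique of size $k_m$ has $\limsup$ less than one.
\end{assumption}

The next theorem is an unconditional reduction.

\begin{theorem}\label{thm:clique}
Let $m=\lfloor n/2\rfloor$ and $1\le k\le m$, and consider any estimator on $n$ leaves.
\begin{enumerate}[label=(\roman*)]
\item Suppose that its risk is at most $R$ for all $D\in\mc D_n$ and all noise satisfying Assumption~\ref{ass:noise} with $\sigma=1$. Then one call to the estimator and polynomial additional time suffice to find a clique of size $k$ in $\mc G(m,k)$ with probability at least
\[
1-\frac{40R}{mk}-me^{-k/50}.
\]
\item If the risk bound is assumed only for independent $\mc N(0,1)$ errors, the same holds with probability at least $1-4000R\log n/(mk)-me^{-k/50}-n^{-6}$.
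\end{enumerate}
\end{theorem}

In part (ii) we follow the usual convention that real random variables can be sampled and passed to the estimator.

\begin{corollary}\label{cor:sharp}
Suppose that Assumption~\ref{ass:pc} holds, and let $R_n$ be the worst-case risk of a randomized polynomial-time estimator under Assumption~\ref{ass:noise} with $\sigma=1$. Then $R_n=\Omega(n^{3/2})$. For standard Gaussian errors alone, its worst-case risk is $\Omega(n^{3/2}/\log n)$.
\end{corollary}

Other values of $\sigma$ follow by scaling. Thus, under the conjecture, Theorem~\ref{thm:upper} is optimal up to a constant factor, and no polynomial-time method comes close to least squares. If the conjecture is assumed only for $k_m\le m^{1/2-\varepsilon}$, for every $\varepsilon>0$, Theorem~\ref{thm:clique} still shows that the exponent $3/2$ is optimal. The instances in part (i) are hierarchical random graphs, so the same conclusions hold in Example~\ref{ex:hrg}.

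\section{Conclusion}\label{sec:conclusion}

Every tree metric can be estimated in polynomial time with risk $O(\sigma^2n^{3/2})$. Under the planted clique conjecture this rate is optimal for sub-Gaussian noise, while the minimax rate is $\sigma^2n\log n$. Two logarithmic questions remain. We do not know whether the factor $\log n\log\log n$ can be avoided when the output must be a tree. For exactly Gaussian noise, our upper and lower bounds for polynomial time differ by a factor $\log n$.

\begin{thebibliography}{99}\small

\bibitem[Agarwala et~al.(1999)]{agarwala1999}
Agarwala, R., V.~Bafna, M.~Farach, M.~Paterson, and M.~Thorup (1999). On the approximability of numerical taxonomy (fitting distances by tree metrics). \emph{SIAM Journal on Computing} 28.

\bibitem[Ailon and Charikar(2011)]{ailon2011}
Ailon, N. and M.~Charikar (2011). Fitting tree metrics: Hierarchical clustering and phylogeny. \emph{SIAM Journal on Computing} 40.

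\bibitem[Alon et~al.(1998)]{alon1998}
Alon, N., M.~Krivelevich, and B.~Sudakov (1998). Finding a large hidden clique in a random graph. \emph{Random Structures \& Algorithms} 13.

\bibitem[Arunachaleswaran et~al.(2022)]{arunachaleswaran2022}
Arunachaleswaran, E.~R., A.~De, and S.~Kannan (2022). Reconstructing ultrametric trees from noisy experiments. arXiv:2206.07672.

\bibitem[Atteson(1999)]{atteson1999}
Atteson, K. (1999). The performance of neighbor-joining methods of phylogenetic reconstruction. \emph{Algorithmica} 25.

\bibitem[Balakrishnan et~al.(2011)]{balakrishnan2011}
Balakrishnan, S., M.~Xu, A.~Krishnamurthy, and A.~Singh (2011). Noise thresholds for spectral clustering. \emph{Advances in Neural Information Processing Systems} 24.

\bibitem[Berthet and Rigollet(2013)]{berthet2013}
Berthet, Q. and P.~Rigollet (2013). Complexity theoretic lower bounds for sparse principal component detection. \emph{Conference on Learning Theory}.

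\bibitem[Brennan et~al.(2018)]{brennan2018}
Brennan, M., G.~Bresler, and W.~Huleihel (2018). Reducibility and computational lower bounds for problems with planted sparse structure. \emph{Conference on Learning Theory}.

\bibitem[Cavalli-Sforza and Edwards(1967)]{cavalli1967}
Cavalli-Sforza, L.~L. and A.~W.~F. Edwards (1967). Phylogenetic analysis: Models and estimation procedures. \emph{American Journal of Human Genetics} 19.

\bibitem[Charikar et~al.(2005)]{charikar2005}
Charikar, M., V.~Guruswami, and A.~Wirth (2005). Clustering with qualitative information. \emph{Journal of Computer and System Sciences} 71.

\bibitem[Chatterjee(2015)]{chatterjee2015}
Chatterjee, S. (2015). Matrix estimation by universal singular value thresholding. \emph{Annals of Statistics} 43.

\bibitem[Clauset et~al.(2008)]{clauset2008}
Clauset, A., C.~Moore, and M.~E.~J. Newman (2008). Hierarchical structure and the prediction of missing links in networks. \emph{Nature} 453.

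\bibitem[Cohen-Addad et~al.(2021)]{cohenaddad2021}
Cohen-Addad, V., D.~Das, E.~Kipouridis, N.~Parotsidis, and M.~Thorup (2021). Fitting distances by tree metrics minimizing the total error within a constant factor. arXiv:2110.02807.

\bibitem[Day(1987)]{day1987}
Day, W.~H.~E. (1987). Computational complexity of inferring phylogenies from dissimilarity matrices. \emph{Bulletin of Mathematical Biology} 49.

\bibitem[Dress(1984)]{dress1984}
Dress, A.~W.~M. (1984). Trees, tight extensions of metric spaces, and the cohomological dimension of certain groups. \emph{Advances in Mathematics} 53.

\bibitem[Gascuel and Steel(2016)]{gascuel2016}
Gascuel, O. and M.~Steel (2016). A `stochastic safety radius' for distance-based tree reconstruction. \emph{Algorithmica} 74.

\bibitem[Gu\'edon and Vershynin(2016)]{guedon2016}
Gu\'edon, O. and R.~Vershynin (2016). Community detection in sparse networks via Grothendieck's inequality. \emph{Probability Theory and Related Fields} 165.

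\bibitem[Jerrum(1992)]{jerrum1992}
Jerrum, M. (1992). Large cliques elude the Metropolis process. \emph{Random Structures \& Algorithms} 3.

\bibitem[Lata{\l}a(2005)]{latala2005}
Lata{\l}a, R. (2005). Some estimates of norms of random matrices. \emph{Proceedings of the American Mathematical Society} 133.

\bibitem[Luo and Gao(2024)]{luo2024}
Luo, Y. and C.~Gao (2024). Computational lower bounds for graphon estimation via low-degree polynomials. \emph{Annals of Statistics} 52.

\bibitem[Ma and Wu(2015)]{ma2015}
Ma, Z. and Y.~Wu (2015). Computational barriers in minimax submatrix detection. \emph{Annals of Statistics} 43.

\bibitem[Mathieu and Schudy(2010)]{mathieu2010}
Mathieu, C. and W.~Schudy (2010). Correlation clustering with noisy input. \emph{ACM--SIAM Symposium on Discrete Algorithms}.

\bibitem[Sleator and Tarjan(1983)]{sleator1983}
Sleator, D.~D. and R.~E. Tarjan (1983). A data structure for dynamic trees. \emph{Journal of Computer and System Sciences} 26.

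\bibitem[Swamy(2004)]{swamy2004}
Swamy, C. (2004). Correlation clustering: Maximizing agreements via semidefinite programming. \emph{ACM--SIAM Symposium on Discrete Algorithms}.

\end{thebibliography}

\appendix

\section{Proofs for Estimation}\label{app:upper}

We first bound the probability of $\mc A^c$. For a unit vector $u$, the variable $u^\top Zu$ is sub-Gaussian with variance proxy at most $2\sigma^2$. The unit sphere has a $1/4$-net with at most $9^n$ points, and $\|Z\|_\op$ is at most twice the maximum of $|u^\top Zu|$ over this net. Hence
\[
\Prob(\mc A^c)\le2\cdot9^n\exp\big(-\eta^2/(16\sigma^2)\big)=2\cdot9^ne^{-4n}\le e^{-n}.
\]

\begin{proofof}{Lemma~\ref{lem:root}}
In this proof we view $T$ as a compact metric tree, with edges of length zero contracted. A \emph{branch} at a point $x$ is the set of leaves in one component of $T\setminus\{x\}$. Leaves located at $x$ belong to no branch. If no branch at $x$ contains both $i$ and $j$, then $D_{ij}=d(x,i)+d(x,j)$. This includes the case in which $i=j$ is located at $x$.

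Let $(\rho,H)$ solve \eqref{eq:root}, and put $\Gamma=H-Z$. On $\mc A$,
\begin{equation}\label{eq:feas}
\rho_i+\rho_j\ge D_{ij}-\Gamma_{ij}\quad\text{for all }i,j,\qquad\|\Gamma\|_\op\le2\eta .
\end{equation}
For every point $y$, the pair $(d(y,\cdot),Z)$ is feasible. Therefore
\begin{equation}\label{eq:opt}
\sum_i\rho_i\le F(y):=\sum_id(y,i)\qquad\text{for all }y\in T .
\end{equation}

\paragraph{Step 1: A stable Helly property}
Choose $x\in T$ to minimize $\sum_i(d(x,i)-\rho_i)_+^2$, and put $\xi_i=(d(x,i)-\rho_i)_+$. Moving $x$ a short distance towards a branch $P$ decreases the distances to the leaves of $P$ and increases all others at the same rate. The derivative of the objective in this direction is $2\sum_{i\notin P}\xi_i-2\sum_{i\in P}\xi_i$, and it is nonnegative. So $\sum_{i\in P}\xi_i\le\|\xi\|_1/2$ for every branch $P$.

Let $\sum'$ denote summation over the ordered pairs $(i,j)$ that do not lie in a common branch at $x$. If such a pair has $\xi_i\xi_j>0$, then $\xi_i+\xi_j=D_{ij}-\rho_i-\rho_j\le\Gamma_{ij}$ by \eqref{eq:feas}. Writing $\xi_P$ for $\xi$ with the coordinates outside $P$ set to zero, we obtain
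\[
\|\xi\|_2^2\|\xi\|_1\le2\sum\nolimits'\xi_i^2\xi_j=\sum\nolimits'\xi_i\xi_j(\xi_i+\xi_j)
\le\xi^\top\Gamma\xi-\sum_P\xi_P^\top\Gamma\xi_P\le4\eta\|\xi\|_2^2 .
\]
Thus $\|\xi\|_1\le4\eta$. The vector $\rho-d(x,\cdot)$ has negative part $\xi$, and its coordinates have a nonpositive sum by \eqref{eq:opt}. Hence $\|\rho-d(x,\cdot)\|_1\le8\eta$.

\paragraph{Step 2: A balanced root}
By \eqref{eq:opt}, $F(x)\le\sum_i\rho_i+\|\xi\|_1\le\min F+4\eta$. Start from $x$ and, as long as some branch has more than $2n/3$ leaves, move towards it. This path never turns back, so it ends at a point $o$ where every branch has at most $2n/3$ leaves. Along the path, $F$ decreases at rate at least $n/3$. Hence $d(x,o)\le12\eta/n$, and $r=d(o,\cdot)$ satisfies
\[
\|\rho-r\|_1\le8\eta+n\,d(x,o)\le20\eta .
\]

\paragraph{Step 3: Clipping}
Fix $i$. By \eqref{eq:decomp},
\[
Y_{ij}-\rho_j=r_i-2G_{ij}+\{Z_{ij}-(\rho_j-r_j)\}.
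\]
Here $G_{ij}\ge0$ for all $j$, and by Step 2 we have $G_{ij}=0$ for at least $n/3$ indices $j$. Since $\sum_jZ_{ij}^2\le\eta^2$, the term in braces exceeds $\beta$ in absolute value for at most
\[
\frac{4\eta^2}{\beta^2}+\frac{40\eta}{\beta}=0.000256\,n+0.32\sqrt n<\frac n6
\]
indices $j$, where we used $n\ge4$. So fewer than $n/6$ of the numbers $Y_{ij}-\rho_j$ exceed $r_i+\beta$, and more than $n/6$ of them are at least $r_i-\beta$. It follows that $|q_i-r_i|\le\beta$. The interval onto which $\rho_i$ is projected therefore contains $r_i$, and $|\hat r_i-r_i|\le\min\{|\rho_i-r_i|,2\beta\}$. Finally, $\|\hat r-r\|_2^2\le\|\hat r-r\|_1\|\hat r-r\|_\infty\le40\eta\beta$.
\end{proofof}

\begin{proofof}{Lemma~\ref{lem:noise}}
Here we use the tree with internal degrees three, keeping the edges of length zero. Deleting an edge divides the leaves into two \emph{sides}. Let $\mc S$ consist of all sides together with $[n]$. Any two members of $\mc S$ are nested, or disjoint, or have union $[n]$.

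For any root, every cluster belongs to $\mc S$. Indeed, we can make the root a vertex by subdividing an edge. The level-$t$ cluster of a leaf $i$ is then the set of leaves below the highest ancestor of $i$ that has depth at least $t$, or $\{i\}$ if there is no such ancestor.

\paragraph{Step 1: Definition of $\Xi$}
For integers $\ell\ge0$, put
\[
\zeta^\ell_{ij}=\zeta_{ij}\ind\{|\zeta_{ij}|>\ell/8\}-\E\big[\zeta_{ij}\ind\{|\zeta_{ij}|>\ell/8\}\big].
\]
Since $\zeta_{ij}$ is centered, $|\zeta_{ij}-\zeta^\ell_{ij}|\le\ell/4$. The Cauchy--Schwarz inequality and the sub-Gaussian tail bound give
\[
\big(\E|\zeta^\ell_{ij}|^4\big)^{1/4}\le2\big(\E\zeta_{ij}^8\big)^{1/8}\,\Prob(|\zeta_{ij}|>\ell/8)^{1/8}\le\delta_\ell:=Ce^{-\ell^2/1024}.
\]

Let $N$ range over the powers of two with $1\le N<2n$. Let $B_{iN}$ be the union of the members of $\mc S$ that contain $i$ and have size at most $N$. If $N<n/2$, these members are nested. Otherwise $n\le2N$. In both cases $|B_{iN}|\le2N$. Let $\mc K_{iN}$ be the family of sides $K\subseteq B_{iN}\setminus\{i\}$ with $|K|>N/4$. Define
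\[
\Lambda_{iN\ell}=\big\|(\zeta^\ell_{jj'})_{j,j'\in B_{iN}}\big\|_\op,
\qquad
M_{iN\ell}=\max_{K\in\mc K_{iN}}\Big|\sum_{j\in K}\zeta^\ell_{ij}\Big|,
\]
where an empty maximum is zero, and set
\[
\Theta_{iN\ell}=8\Lambda_{iN\ell}+4M_{iN\ell}+2^{\ell+9}\,\frac{\Lambda_{iN\ell}^2}{N},
\qquad
\Xi=\sum_{i=1}^n\sum_N\sum_{\ell\ge0}(2\ell+3)\,\Theta_{iN\ell}.
\]
None of these quantities involves the root.

\paragraph{Step 2: The expectation of $\Xi$}
The theorem of \citet{latala2005} states that a matrix $A$ with independent centered entries satisfies
\[
\E\|A\|_\op\le C\Big\{\max_i\Big(\sum_j\E A_{ij}^2\Big)^{1/2}+\max_j\Big(\sum_i\E A_{ij}^2\Big)^{1/2}+\Big(\sum_{i,j}\E A_{ij}^4\Big)^{1/4}\Big\}.
\]
Applying it to the upper triangular part of $\zeta^\ell$ on $B_{iN}$ gives $\E\Lambda_{iN\ell}\le C\delta_\ell\sqrt N$.

Next, bound $\Lambda_{iN\ell}^4$ by the trace of the fourth power. A closed walk $(j_1,j_2,j_3,j_4)$ contributes to the expected trace only if $j_1=j_3$ or $j_2=j_4$. Hence $\E\Lambda_{iN\ell}^4\le2(2N)^3\delta_\ell^4$, and $\E\Lambda_{iN\ell}^2\le4\delta_\ell^2N^{3/2}$.

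The members of $\mc K_{iN}$ all omit $i$, so any two are nested or disjoint. The minimal members are disjoint and have size above $N/4$, so there are at most eight of them. The members that contain a given minimal member form a chain. Along a chain, the sums $\sum_{j\in K}\zeta^\ell_{ij}$ form a martingale whose final variance is at most $2N\delta_\ell^2$. Doob's inequality gives $\E M_{iN\ell}^2\le8\cdot4\cdot2N\delta_\ell^2$.

Combining the three bounds,
\[
\E\,\Xi\le Cn\sum_N\sqrt N\sum_{\ell\ge0}(2\ell+3)\big(\delta_\ell+2^\ell\delta_\ell^2\big)\le Cn^{3/2}.
\]
The rest of the proof is deterministic.

\paragraph{Step 3: Decomposition at one level}
Fix a root and a level $t\in\mc T$. The matrix
\[
I^\ell=X^{t-\ell-1}-X^{t-\ell}+X^{t+\ell}-X^{t+\ell+1}
\]
is the indicator of the pairs $i\ne j$ with $G_{ij}-t\in[-\ell-1,-\ell)\cup[\ell,\ell+1)$. Each pair satisfies this for exactly one $\ell\ge0$, and then $|\zeta_{ij}-\zeta^\ell_{ij}|\le\ell/4\le|G_{ij}-t|/4$. With $Q^\ell_{ij}=\zeta^\ell_{ij}I^\ell_{ij}$, it follows that
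\begin{equation}\label{eq:shells}
\langle\zeta,\hat X^t-X^t\rangle\le\frac14\mc E_t+\sum_{\ell\ge0}\langle Q^\ell,\hat X^t-X^t\rangle .
\end{equation}
The matrix $Q^\ell$ is block diagonal with respect to the clusters of level $t-\ell-1$.

\paragraph{Step 4: One block}
Let $s_i(u)$ be the size of the level-$u$ cluster of $i$. Call $i$ \emph{light} for $(t,\ell)$ if
\[
s_i(t+\ell+1)\le\tfrac12\,s_i(t-\ell-1).
\]
Fix $\ell$ and a cluster $U$ of level $t-\ell-1$. Choose $N$ with $N/2<|U|\le N$, and let $Q$ be the block of $Q^\ell$ on $U$. Let $L$ be the set of light leaves in $U$, and put $K=U\setminus L$. Either $K$ is empty, or it is a single cluster of level $t+\ell+1$ with $|K|>|U|/2>N/4$. We record three facts.
\begin{enumerate}[label=(\alph*)]
\item $Q$ vanishes on $K\times K$.
\item $\|Q\|_\op\le4\Lambda_{iN\ell}$ for every $i\in U$. Indeed, $U\subseteq B_{iN}$, and entrywise multiplication by the matrix of an equivalence relation does not increase the operator norm.
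\item $|\sum_{j\in K}Q_{ij}|\le M_{iN\ell}$ for every $i\in L$. Indeed, $K$ lies in one cluster of each level up to $t+\ell+1$, so $I^\ell_{ij}$ is the same for all $j\in K$. Moreover, $K\in\mc K_{iN}$ if it is nonempty.
\end{enumerate}

Any $X\in\mc X$ is the Gram matrix of unit vectors $v_1,\dots,v_n$. Let $\bar v$ be the average of $v_j$ over $K$, and put
\[
V(X)=\sum_{j\in K}\|v_j-\bar v\|_2^2=\frac1{|K|}\sum_{j,j'\in K}(1-X_{jj'}).
\]
If $K$ is empty, take $\bar v=0$ and $V(X)=0$. By (a),
\[
\sum_{i,j\in U}Q_{ij}X_{ij}=\sum_{i,j\in L}Q_{ij}\,v_i^\top v_j+2\sum_{i\in L}v_i^\top\bar v\sum_{j\in K}Q_{ij}+2\sum_{i\in L,\,j\in K}Q_{ij}\,v_i^\top(v_j-\bar v).
\]
For arbitrary vectors, $|\sum_{i,j}Q_{ij}\,x_i^\top y_j|\le\|Q\|_\op(\sum_i\|x_i\|_2^2)^{1/2}(\sum_j\|y_j\|_2^2)^{1/2}$. Together with (c), this gives
\begin{equation}\label{eq:gram}
\Big|\sum_{i,j\in U}Q_{ij}X_{ij}\Big|\le|L|\,\|Q\|_\op+2\sum_{i\in L}M_{iN\ell}+2\|Q\|_\op\sqrt{|L|\,V(X)} .
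\end{equation}

Distinct $j,j'\in K$ satisfy $G_{jj'}-t\ge1$ and $X^t_{jj'}=1$. So $V(X^t)=0$ and $V(\hat X^t)\le4\mc E_t(K)/N$, where $\mc E_t(K)$ is the contribution of $K\times K$ to $\mc E_t$. By the inequality of arithmetic and geometric means,
\[
2\|Q\|_\op\sqrt{|L|\,V(\hat X^t)}\le2^{-\ell-3}\mc E_t(K)+2^{\ell+5}\,\frac{|L|\,\|Q\|_\op^2}{N}.
\]
Apply \eqref{eq:gram} to $\hat X^t$ and to $X^t$, and use (b). The result is
\[
\sum_{i,j\in U}Q_{ij}(\hat X^t_{ij}-X^t_{ij})\le2^{-\ell-3}\mc E_t(K)+\sum_{i\in L}\Theta_{iN\ell}.
\]

\paragraph{Step 5: Summation}
For fixed $\ell$, the sets $K$ that come from different blocks are disjoint. Since $\sum_{\ell\ge0}2^{-\ell-3}=1/4$, inequality \eqref{eq:shells} becomes
\begin{equation}\label{eq:onelevel}
\langle\zeta,\hat X^t-X^t\rangle\le\frac12\mc E_t+\sum_{i,N,\ell}\Theta_{iN\ell}\,\ind\{t\in J_{iN\ell}\}.
\end{equation}
Here $J_{iN\ell}$ is the set of $t$ such that $i$ is light for $(t,\ell)$ and $N/2<s_i(t-\ell-1)\le N$. If $t,t'\in J_{iN\ell}$, then
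\[
s_i(t'-\ell-1)>N/2\ge s_i(t+\ell+1).
\]
The function $s_i$ is nonincreasing, so $t'-t<2\ell+2$. Consequently $h\,|J_{iN\ell}\cap h\Z|\le2\ell+2+h\le2\ell+3$. Multiplying \eqref{eq:onelevel} by $h$ and summing over $t\in\mc T$ proves the lemma.
\end{proofof}

\begin{proofof}{Theorem~\ref{thm:upper}}
By scaling, assume $\sigma=1$. Work first on $\mc A$, and root $T$ at the point given by Lemma~\ref{lem:root}. All matrices in the next display are given a zero diagonal:
\[
W=G+\zeta+b,\qquad \zeta=-Z/2,\qquad b_{ij}=\tfrac12\{(\hat r_i-r_i)+(\hat r_j-r_j)\}\quad(i\neq j).
\]
By Lemma~\ref{lem:root}, $\|b\|_\F^2\le n\|\hat r-r\|_2^2\le Cn^{3/2}$, and $|W_{ij}-G_{ij}|\le\eta/2+2\beta=w$.

The entries of $\hat X^t$ lie in $[0,1]$, so
\[
\sum_{i\ne j}(G_{ij}-t)(\hat X^t_{ij}-X^t_{ij})=-\mc E_t .
\]
Since $X^t$ is feasible in \eqref{eq:level}, we get $\mc E_t\le\langle\zeta+b,\hat X^t-X^t\rangle$. Put
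\[
\mc E=h\sum_{t\in\mc T}\mc E_t,\qquad \Delta_{ij}=h\sum_{t\in\mc T}|\hat X^t_{ij}-X^t_{ij}| .
\]
Lemma~\ref{lem:noise} holds for all roots and all $\mc T$, so it applies although both depend on the data. It gives
\begin{equation}\label{eq:basic}
\mc E\le2\,\Xi+2\|b\|_\F\|\Delta\|_\F .
\end{equation}

Fix $i\ne j$, and let $\nu$ be the measure with mass $h|\hat X^t_{ij}-X^t_{ij}|$ at each $t\in\mc T$. Its total mass is $\Delta_{ij}$, and it gives mass at most $2u+h$ to an interval of length $2u$. Therefore
\[
\int|t-G_{ij}|\,\nu(dt)\ge\int_0^\infty(\Delta_{ij}-h-2u)_+\,du=\tfrac14(\Delta_{ij}-h)_+^2 .
\]
Summing over pairs and using \eqref{eq:basic},
\[
\|\Delta\|_\F^2\le2n^2h^2+8\mc E\le2n^2h^2+16\,\Xi+16\|b\|_\F\|\Delta\|_\F .
\]
Hence $\|\Delta\|_\F^2\le4n^2h^2+32\,\Xi+256\|b\|_\F^2$.

Because $|W_{ij}-G_{ij}|\le w$, replacing $\hat X^t$ by $X^t$ in the definition of $\hat G_{ij}$ yields $h\lfloor G_{ij}/h\rfloor$. So $|\hat G_{ij}-G_{ij}|\le h+\Delta_{ij}$. Also $\hat D_{ij}-D_{ij}=2b_{ij}-2(\hat G_{ij}-G_{ij})$ and $n^2h^2=n^{3/2}$. It follows that
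\[
\|\hat D-D\|_\F^2\le C\big(n^{3/2}+\Xi\big)\qquad\text{on }\mc A .
\]

For any data, \eqref{eq:final} gives $|\hat D_{ij}-Y_{ij}|=2|W_{ij}-\hat G_{ij}|\le2(w+h)\le C\sqrt n$. By the Cauchy--Schwarz inequality,
\[
\E\big[\|\hat D-D\|_\F^2\,\ind_{\mc A^c}\big]\le Cn^3e^{-n}+2\big(\E\|Z\|_\F^4\big)^{1/2}e^{-n/2}\le C .
\]
The theorem now follows from $\E\,\Xi\le Cn^{3/2}$.
\end{proofof}

\section{Proofs for Optimality}\label{app:lower}

\begin{proofof}{Theorem~\ref{thm:minimax}}
(i) There are $(2n-5)!!\le(2n)^n$ trees with leaf set $[n]$ and internal degrees three. The metrics on each form a closed polyhedral cone of dimension at most $2n-3$. So $\hat D^{\mathrm{LS}}$ exists, and $\hat D^{\mathrm{LS}}-D$ lies in one of at most $(2n)^n$ fixed subspaces of dimension at most $2n$. Let $\mc U$ be a union of $1/2$-nets of their unit spheres, with $|\mc U|\le(2n)^n5^{2n}$. Optimality gives
\[
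\|\hat D^{\mathrm{LS}}-D\|_\F^2\le2\langle Z,\hat D^{\mathrm{LS}}-D\rangle\le4\|\hat D^{\mathrm{LS}}-D\|_\F\max_{A\in\mc U}|\langle Z,A\rangle| .
\]
Each $\langle Z,A\rangle$ is sub-Gaussian with variance proxy at most $2\sigma^2$. The expected square of the maximum is therefore at most $C\sigma^2\log(2|\mc U|)\le C\sigma^2n\log n$.

(ii) Let $m=\lfloor n/2\rfloor$ and $s=\lceil m/2\rceil$. At most $\binom ms(m-s)!=m!/s!$ permutations of $[m]$ agree with a given permutation in $s$ or more places. A greedy choice therefore gives a set $\Pi$ of at least $s!$ permutations, any two of which differ in more than $m/2$ places. For large $m$, $\log|\Pi|\ge\frac14m\log m$.

Let $\lambda^2=\sigma^2(\log m)/16$. For $\pi\in\Pi$, let $D^\pi$ be the metric of Example~\ref{ex:clusters} with $\alpha=\lambda$, $\gamma=2\lambda$ and blocks $\{i,m+\pi(i)\}$, plus a singleton if $n$ is odd. For distinct $\pi,\pi'\in\Pi$,
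\[
2m\lambda^2\le\|D^\pi-D^{\pi'}\|_\F^2\le4m\lambda^2 .
\]
The Kullback--Leibler divergence between the corresponding laws of $Y$ is $\|D^\pi-D^{\pi'}\|_\F^2/(4\sigma^2)\le\frac14\log|\Pi|$. By Fano's inequality, every rule for identifying a uniformly chosen $\pi$ errs with probability at least $1/2$ when $m$ is large. Apply this to the rule that selects the $D^\pi$ nearest to a given estimator. For some $\pi$, the risk is at least $\frac12\cdot\frac14\cdot2m\lambda^2\ge c\sigma^2n\log n$.
\end{proofof}

\begin{proofof}{Theorem~\ref{thm:clique}}
Let $K^*$ be the planted clique of the input graph. Add $n-m$ new vertices, and place $\lfloor m/k\rfloor$ disjoint cliques of size $k$ among them. Link every other pair that contains a new vertex independently with probability $1/2$. Then relabel all $n$ vertices by a uniformly random permutation, and call the resulting adjacency matrix $A$.

The new graph has $p=1+\lfloor m/k\rfloor$ designated cliques, which cover $pk\ge m$ vertices. Before relabeling, the law of the graph given $K^*$ is invariant under exchanging any two of these cliques. Hence, after relabeling, $K^*$ is uniform among them conditionally on $A$ and on the unordered family of cliques.

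\paragraph{Step 1: The noisy tree metric}
For $\mu\in(0,1]$, let $D$ equal $2-\mu$ on distinct vertices of a designated clique and $2$ on all other distinct pairs. This is a tree metric by Example~\ref{ex:clusters}.

In case (i), take $\mu=1$ and $Y_{ij}=3-2A_{ij}$ for $i\ne j$. Given the cliques, $Y-D$ is zero within them and has independent uniform signs on the other pairs. So Assumption~\ref{ass:noise} holds with $\sigma=1$.

In case (ii), take $\mu=1/(10\sqrt{\log n})$. Let $P_0=\mc N(0,1)$ and $P_1=\mc N(-\mu,1)$, and let $P_1'$ be $P_1$ conditioned on $dP_1/dP_0\le3/2$. For a standard normal variable $g$, the excluded event has probability
\[
\Prob\big(g>\mu^{-1}\log(3/2)-\mu/2\big)\le\Prob\big(g>4\sqrt{\log n}\big)\le n^{-8}.
\]
Thus $dP_1'/dP_0\le2$, and $2P_0-P_1'$ is a probability measure. Both measures can be sampled by rejection from $P_0$. Independently for $i<j$, draw $Y_{ij}-2$ from $P_1'$ if $A_{ij}=1$ and from $2P_0-P_1'$ otherwise. Given the cliques, these variables are independent, with law $P_1'$ within cliques and $P_0$ elsewhere. Replacing $P_1'$ by $P_1$ gives exactly standard Gaussian noise, and changes the joint law of $Y$, the cliques and $K^*$ by at most $n^{-6}$ in total variation. We make this replacement in Step 2.

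\paragraph{Step 2: Approximate recovery}
Let $\hat D$ be the output of the given estimator on $Y$, and put
\[
S_i=\{i\}\cup\{j\ne i:\hat D_{ij}<2-\mu/2\}.
\]
If $i$ belongs to a designated clique $K$, then every $j$ in the symmetric difference $S_i\triangle K$ has $|\hat D_{ij}-D_{ij}|\ge\mu/2$. The sum of $|S_i\triangle K|$ over all $pk$ clique vertices therefore has expectation at most $4R/\mu^2$. By the symmetry noted above,
\[
\E\min_{i\in K^*}|S_i\triangle K^*|\le\frac{4R}{\mu^2pk}\le\frac{4R}{\mu^2m}.
\]
By Markov's inequality, some $i\in K^*$ has $|S_i\triangle K^*|\le k/10$, except with probability at most $40R/(\mu^2mk)$.

\paragraph{Step 3: Exact recovery}
For each original vertex $i$, delete the new vertices from $S_i$. Let $K_i$ be the set of original vertices whose closed neighborhood in the input graph contains at least $0.8k$ elements of $S_i$. Return any $K_i$ that is a clique of size $k$.

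By Hoeffding's inequality, every original vertex outside $K^*$ has at most $0.6k$ neighbors in $K^*$, except with probability $me^{-k/50}$. Suppose that this holds and that $|S_i\triangle K^*|\le k/10$. Then the closed neighborhood of a vertex in $K^*$ contains at least $0.9k$ elements of $S_i$, while that of any other original vertex contains at most $0.7k$. Hence $K_i=K^*$. Adding the failure probabilities proves both parts.
\end{proofof}

\begin{proofof}{Corollary~\ref{cor:sharp}}
Suppose that $\varepsilon_n=R_n/m^{3/2}\to0$ along a subsequence, where $m=\lfloor n/2\rfloor$. Passing to a further subsequence, we may assume that $n$ has a fixed parity. For these $m$, take
\[
k_m=\big\lceil\max\{\sqrt{\varepsilon_nm},\ \log^2m\}\big\rceil ,
\]
and take $k_m=\lceil\log^2m\rceil$ for all other $m$. Then $k_m=o(\sqrt m)$. Along the subsequence, the algorithm of Theorem~\ref{thm:clique}(i) fails with probability at most $40\sqrt{\varepsilon_n}+o(1)$. This contradicts Assumption~\ref{ass:pc}. For Gaussian errors, use part (ii) and replace $R_n$ by the Gaussian risk multiplied by $\log n$.
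\end{proofof}

\end{document}
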